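\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\lead}{\mathrm{lead}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\chow}{\vec{\chi}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}

\begin{document}
\title{Ackermann hardness of the Chow Parameters Problem\\ for polynomial threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A degree-$d$ polynomial threshold function (PTF) on $\bits^n$ is determined by its Fourier coefficients of degree at most $d$, its \emph{degree-$d$ Chow parameters}. De, Diakonikolas, Feldman and Servedio showed that for $d=1$ the function can be reconstructed to error $\eps$ in time polynomial in $n$ and quasi-polynomial in $1/\eps$, and asked about higher degrees. The only known algorithm for $d\ge2$, due to Diakonikolas and Kane, has an Ackermann-type dependence on $1/\eps$. Its authors expected that this could be made quasi-polynomial.

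We show that the Ackermann-type running time is inherent, even if the parameters are given \emph{exactly} and the output may be any circuit. Unless $\NP=\RP$, for no fixed $d\ge 2$ is there an algorithm whose running time is polynomial in $n$ and $F_d(\gamma\log(1/\eps))$. Here $F_d$ is the $d$-th function of the fast-growing hierarchy and $\gamma>0$ is an absolute constant. So degree $2$ has no fully polynomial approximation scheme, degree $3$ needs non-elementary time in $1/\eps$, and no primitive recursive dependence on $1/\eps$ serves all degrees.

The proof has two ingredients. The first is a way to negate a PTF on a large set while moving its Chow vector by a tiny, exactly prescribed amount. The second is an encoding of a circuit in a PTF whose Chow vector can be computed without counting the circuit's satisfying assignments, except in one direction. The two effects are made to cancel.
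\end{abstract}

\section{Introduction}

\subsection{Background and motivation.}
A \emph{degree-$d$ PTF} is a function $f:\bits^n\to\bits$ of the form $\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$. Its \emph{Chow vector} is $\chow_f=(\widehat f(S))_{|S|\le d}$, where $\widehat f(S)=\E[f(x)\chi_S(x)]$ and $\chi_S(x)=\prod_{i\in S}x_i$. Unless stated otherwise, $x$ is uniform. Chow \cite{Chow} for $d=1$, and Bruck \cite{Bruck} in general, proved that no other Boolean function has the same Chow vector as $f$. Their argument does not say how to recover $f$.

\begin{quote}
{\bf The degree-$d$ Chow Parameters Problem.} The input is $\eps>0$ and the exact Chow vector of a degree-$d$ PTF $f$. A \emph{reconstruction algorithm} must output, with probability at least $3/4$, a circuit $h$ such that $\Pr[h(x)\ne f(x)]\le\eps$.
\end{quote}

This is the most permissive of the usual formulations. A lower bound for it also applies when the input is approximate or $h$ has to be a PTF.

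\medskip\noindent{\bf Prior Work.}
For $d=1$ the problem arose in circuit design and later in voting theory and learning theory; see \cite{OS}. O'Donnell and Servedio \cite{OS} gave the first algorithm that is polynomial for each fixed $\eps$. De, Diakonikolas, Feldman and Servedio \cite{DDFS} reduced the running time to $\tilde O(n^2)(1/\eps)^{O(\log^2(1/\eps))}$. They noted that their algorithm would extend to degree $d$ given a robust form of Bruck's theorem, and posed this as an open problem.

Diakonikolas and Kane \cite{DK} proved such a theorem. The resulting algorithm runs in time $\tilde O(n^{2d})\poly(1/\kappa)$, where $1/\kappa$ grows like $\mathrm{Ackermann}(d+O(1),1/\eps)$. They expressed the belief that $1/\kappa$ can be taken quasi-polynomial in $1/\eps$ for each fixed $d$.

The hardness results we know of concern other tasks. For $d=1$ it is \#P-hard to decide whether a vector is the Chow vector of a bounded function \cite{GNR}, and NP-hard to decide whether a weighted voting game with exactly prescribed power indices exists \cite{DP}. Recovering a graphical model from its sufficient statistics is also hard in general \cite{BGS,Mon}. We know of no earlier hardness result for approximating a threshold function from a vector that is promised to be its Chow vector.

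\subsection{Our results.}
Let $F_1(x)=2x$, and let $F_{k+1}(x)$ be the result of applying $F_k$ to $x$ a total of $x$ times. Thus $F_2(x)=2^xx$, and $F_3(x)$ is at least a tower of $x$ twos.

\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $\gamma>0$ such that, unless $\NP=\RP$, for no fixed $d\ge2$ does the degree-$d$ problem have a reconstruction algorithm with running time
\[
\poly\big(n,\;F_d(\lceil\gamma\log(1/\eps)\rceil)\big).
\]
In particular, time $\poly(n,1/\eps)$ is impossible for $d=2$, and time $\poly(n)\,G(1/\eps)$ with $G$ elementary is impossible for $d=3$. For every primitive recursive $G$, time $\poly(n)\,G(1/\eps)$ is impossible for some $d$.
\end{theorem}

So the algorithm of \cite{DK} lies at the correct level of the Ackermann hierarchy, up to an additive constant. The dependence on $d$ is equally bad when the error is a fixed constant. Let $\alpha(N)=\min\{d\ge 2:F_d(2)\ge N\}$, an inverse Ackermann function.

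\begin{theorem}[Constant error]\label{thm:const}
There is an absolute constant $\eps_0>0$ with the following property. Suppose that one algorithm solves the problem for all $d$, with error $\eps_0$, in time $G(d)\,n^{O(d)}$ for a primitive recursive $G$. Then $\NP\subseteq\mathsf{BPTIME}(N^{O(\alpha(N))})$.
\end{theorem}

\subsection{The main technical result.}
Both theorems come from one reduction. For a Boolean circuit $\phi$, let $\#\phi$ be the number of its satisfying assignments. The size of $\phi$ counts gates and inputs.

\begin{theorem}[Reduction]\label{thm:red}
There is an absolute constant $C$ such that the following holds. Let $d,r\ge2$, and let $\phi$ be a circuit of size $N$ with $r\le N\le F_d(r)$. There are degree-$d$ PTFs $f_+,f_-$ on $n=O(N+d)$ variables, a set $A\subseteq\bits^n$ and a vector $\vec\alpha$ such that:
\begin{enumerate}
\item[(a)] $\vec\alpha=\chow_{f_+}$ if $\#\phi=0$, and $\vec\alpha=\chow_{f_-}$ if $\#\phi=1$;
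\item[(b)] $A$ has measure $2^{-Cr}$, and $f_-=-f_+$ on $A$;
\item[(c)] from $(d,r,\phi)$ one can compute $\vec\alpha$, and sample $(x,f_+(x))$ for a uniform $x\in A$, in time $(N+d)^{O(d)}$.
\end{enumerate}
\end{theorem}

\noindent{\bf Discussion.}
It would not suffice to exhibit two distant PTFs with nearby Chow vectors. That only limits algorithms that read their input to low precision, and ours may read all of it. The reduction must write down the exact Chow vector of a PTF without knowing which PTF it is, although computing even one Chow parameter is \#P-hard in general.

\medskip\noindent{\bf Techniques.}
We control the Chow vector by compiling circuits into linear equations through the masking scheme of Ishai, Sahai and Wagner \cite{ISW}. The idea of using such locally simulatable encodings to prove hardness of a problem about marginals is due to Broadbent and Grilo \cite{BG}, in a quantum setting. The recursion that produces $F_d$ parallels the effective Hilbert basis argument behind the upper bound of \cite{DK}.

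\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} collects the tools and Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:constr} defines $f_\pm$, and Section~\ref{sec:analysis} computes their Chow vectors. Section~\ref{sec:main} proves the three theorems.

\section{Mathematical Preliminaries}\label{sec:prelim}

\subsection{Conventions and standard facts.}
We use two kinds of input variables. A \emph{bit} takes values in $\bits$. A \emph{data variable} $w$ takes values in $\{0,1\}$ and stands for the cube coordinate $\tilde w=1-2w$. A \emph{trit} is an expression $z=(u+u')/2$ in two bits of its own. Thus $z\ne0$ if $u=u'$, and $z=0$ if $u=-u'$.

For a list $L=(p_1,p_2,\dots)$ of polynomials, let $\lead(L)(x)$ be the sign of the first nonzero value $p_k(x)$, and $0$ if there is none. Taking $\sum_k\Gamma^{-k}p_k$ with $\Gamma$ large gives the following.

\begin{fact}\label{fact:lead}
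If the $p_k$ have degree at most $d$ and no common zero on the cube, then $\lead(L)$ is a degree-$d$ PTF.
\end{fact}

The value $F_k(x)$ is nondecreasing in $k$ and $x$. Every primitive recursive function is eventually dominated by some $F_k$, and every elementary function by $F_3$ \cite{LW}.

Valiant and Vazirani \cite{VV} gave a randomized polynomial-time reduction from satisfiability to the promise problem of telling $\#\phi=0$ from $\#\phi=1$. A bounded-error polynomial-time algorithm for that problem implies $\NP=\RP$.

\subsection{Masked circuits.}
Fix $j=10$. A \emph{sharing} of $a\in\{0,1\}$ is a vector $(a_1,\dots,a_j)\in\{0,1\}^j$ with XOR equal to $a$. Consider a circuit of AND and NOT gates in which every output is produced by its own AND gate; append $a\wedge a$ if necessary. Its \emph{masked version} \cite{ISW} works on sharings.

Each input is given as a uniformly random sharing. A NOT gate complements the first share. An AND gate with input sharings $a,b$ draws fresh random values $r_{ik}$ for $i<k$ and computes, one binary operation at a time,
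\[
r_{ki}=(r_{ik}\oplus a_ib_k)\oplus a_kb_i\quad(i<k),\qquad
o_i=a_ib_i\oplus\bigoplus_{k\ne i}r_{ik}.
\]
The vector $o$ is a sharing of $a\wedge b$. A \emph{wire} is any share, random value or intermediate result.

\begin{lemma}[\cite{ISW}]\label{lem:isw}
Fix the inputs of the original circuit.
\begin{enumerate}
\item[(a)] Each output sharing is uniform among the sharings of its value.
\item[(b)] The joint law of any four wires does not depend on the inputs, and can be computed in polynomial time.
\end{enumerate}
\end{lemma}

Appendix~\ref{app} gives the proof, including the statement about computability.

\subsection{Networks of linear equations.}
Let $a,b$ be data variables or their complements, and let $p,q$ be new data variables. The \emph{half-adder equation} $a+b-2p-q=0$ has the unique solution $p=a\wedge b$, $q=a\oplus b$.

Write one such equation for each binary operation of a masked circuit, in order of execution. We call this list a \emph{network}. The input shares and the random values are unconstrained data variables, so the inputs of the original circuit are uniform.

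The first $e$ equations hold with probability $4^{-e}$. Conditioned on that event, the variables they involve are distributed as in a run of the masked circuit. All other variables remain independent and uniform.

A \emph{register} consists of $j$ share variables and the variables of a chain of $j-1$ half-adders that computes their XOR. The last variable of the chain is the register's \emph{value}. A network \emph{writes} an output to a register if it uses the register's share variables as that output's shares and then lists the equations of the chain. Several networks may write to the same register. The variables of a network that lie in no register are \emph{private}.

\begin{lemma}\label{lem:net}
Condition on all equations of a network and on the inputs of the original circuit.
\begin{enumerate}
\item[(a)] If $w$ is private, then $\E[\tilde w]$ does not depend on the inputs.
\item[(b)] If $w$ lies in a register to which the value $a$ is written, then $\E[\tilde w]=\alpha_w+\beta_wa$. The numbers $\alpha_w,\beta_w$ depend only on the position of $w$ in the register.
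\end{enumerate}
\end{lemma}
\begin{proof}
A private variable is a function of at most two wires, so (a) follows from Lemma~\ref{lem:isw}(b). A register variable is a fixed function of the output sharing. By Lemma~\ref{lem:isw}(a) its mean depends only on $a\in\{0,1\}$, and so is affine in $a$.
\end{proof}

\section{Proof overview}\label{sec:overview}

Consider the pairs of $(T+1)$-bit integers $(U,V)=(W+1,W)$ and $(W,W+1)$, for $0\le W<2^T$, with the sign $\delta=U-V$. This sign is linear in the binary digits. Yet its correlation with each digit telescopes over $W$. The correlation vanishes for every digit but the top one, where it is of order $2^{-T}$.

So if we negate a function on such a set, its low-degree coefficients change by only $2^{-T}$ times the measure of the set. We cancel this change exactly by negating a second set of the same kind, whose measure is $2^{-T}$ times smaller. Being rarer, the second set can afford a larger $T$. Repeating gives a chain of \emph{stages}. Negating all of them changes the function on a large set, and leaves one tiny residue in the Chow vector.

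The negated sets must be cut out by equations of degree $d$. Each stage therefore has \emph{markers}, polynomials of degree $d-1$ that switch on the linear equations of a network. The auxiliary variables of these equations could themselves correlate with $\delta$. Masking ensures that they do not.

Each stage also has a \emph{rail}, a polynomial of degree $d-1$ that multiplies $U-V$ and vanishes at all earlier stages. With linear rails, each later stage costs the first stage a constant factor in measure. With rails of higher degree, one vanishing factor disables a whole subtree of later stages. This is the source of $F_d$.

Finally, on a rare set we run a masked evaluation of $\phi$. Its contribution to the Chow vector is known except for a multiple of $\#\phi$. We arrange that raising $\#\phi$ by one exactly offsets negating the chain.

\section{The construction}\label{sec:constr}

Put $\ell=d-1$, and let $\nu\le N$ be the number of inputs of $\phi$. We use two absolute integer constants, first $B$ and then $M$, each chosen sufficiently large.

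\subsection{Stages.}
Define
\[
\lambda_0=Br,\qquad \lambda_{i+1}=\lambda_i+\lceil\lambda_i/B\rceil,\qquad
\mu_i=2^{-M\lambda_i},\qquad T_i=M(\lambda_{i+1}-\lambda_i).
\]
Then
\begin{equation}\label{eq:basic}
\mu_{i+1}=2^{-T_i}\mu_i,\qquad 1\le T_i\le 2M\lambda_i/B,\qquad i<\sum_{v\le i}\lambda_v\le(B+1)\lambda_i .
\end{equation}
Build a rooted tree whose nodes are numbered $0,1,2,\dots$ in depth-first preorder. Node $i$ has $B\lambda_i$ children if its depth is less than $\ell$, and none if its depth is $\ell$.

\begin{claim}
The last node $i$ of the tree satisfies $\lambda_i\ge F_d(r)$.
\end{claim}
\begin{proof}
We show that if $i$ has depth $\ell-h$, with $h\ge1$, then its last descendant $i'$ satisfies $\lambda_{i'}\ge F_{h+1}(\lambda_i)$. For $h=1$ we have $\lambda_{i'}\ge(1+1/B)^{B\lambda_i}\lambda_i\ge F_2(\lambda_i)$. For $h>1$, the subtree of each of the at least $\lambda_i$ children applies at least $F_h$ to the current value. Now take $i=0$ and $h=\ell$.
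\end{proof}

Let $K$ be the first node with $\lambda_K\ge N$, and discard all later nodes. The nodes $0,\dots,K$ are the \emph{stages}. Note that $K=O(\log N)$ and $\lambda_{K+1}=O(N)$.

\subsection{Cells and markers.}
There are two kinds of \emph{cells}.
\begin{itemize}
\item The \emph{chain cells}. Stage $0$ has one, called cell $0$. Each stage $i\ge1$ has two, called $(i,\eta)$ for $\eta=\pm1$.
\item The $2^j$ \emph{circuit cells}, indexed by the vectors $\omega=(\omega_0,\dots,\omega_j)\in\bits^{j+1}$ with $\prod_k\omega_k=1$. They belong to stage $K$.
\end{itemize}
The \emph{marker tree} consists of the stages of depth less than $\ell$, with the cells as leaves. A cell is attached to its stage, or to the parent of its stage if that stage has depth $\ell$.

Give each non-root node $v$ of the marker tree a trit $s_v$. Let $X_v$ be the product of the trits on the path from the root to $v$, with $X_0=1$. For each internal node $p$ we have the \emph{selection polynomial}
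\[
X_p\cdot\Big(\sum_{v\text{ child of }p}s_v^2-1\Big),
\]
of degree at most $d$. All of these vanish exactly when there is a root-to-leaf path whose trits are nonzero and whose siblings' trits are all zero. Its leaf is then unique, and we say that this cell is \emph{selected}.

The \emph{marker} of cell $c$ is $m_c=X_c$, multiplied by $\ell-\mathrm{depth}(c)$ bits from a common pool of $\ell$ padding bits. So $m_c$ has exactly $\ell$ factors. Given that $c$ is selected, these factors are independent uniform signs and all other markers vanish. We call the bits introduced in this subsection \emph{marker bits}.

\subsection{Rails.}
The \emph{rail variables} are arranged in $\ell$ levels. Level $k$ contains one \emph{initial} variable, which is a single bit, and a trit $z_v$ for each stage $v$ of depth $k$. Level $\ell$ also contains trits $t_0,\dots,t_j$. A \emph{tuple} is a product of one variable from each level.

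The \emph{rail} $R_i$ is the tuple that uses, in each level, the trit $z_v$ with the largest $v\le i$, or the initial variable if there is none. For $i\ge1$, $R_i$ arises from $R_{i-1}$ by replacing one factor $z_i^-$ with $z_i$. Let $Q_k$ be the tuple obtained from $R_K$ by replacing its level-$\ell$ factor with $t_k$.

Each cell has \emph{rail conditions}.
\begin{itemize}
\item A chain cell of stage $i$ requires $t_0=\dots=t_j=0$. It requires $z_v=0$ for each stage $v>i$ whose parent is $i$ or an ancestor of $i$. Cell $(i,\eta)$ also requires that all factors of $R_{i-1}$ and $R_i$ be nonzero and that $z_i=\eta z_i^-$.
\item Circuit cell $\omega$ requires that all factors of $R_K$ be nonzero. It requires each $t_k$ to equal $\omega_k$ times the level-$\ell$ factor of $R_K$.
\end{itemize}
We write these conditions as linearly independent \emph{rail equations} $u\pm u'=0$, each between two bits of the same level. Each equation halves the probability.

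For a cell $c$ of stage $i$, put $\rho=R_i$. Define a vector $\zeta_c$ indexed by tuples, with $\be_\tau$ denoting the unit vector of the tuple $\tau$:
\[
\zeta_0=\be_{R_0},\qquad \zeta_{(i,\eta)}=\be_{R_i}+\eta\,\be_{R_{i-1}},\qquad
\zeta_\omega=\be_{R_K}+\sum_{k=0}^j\omega_k\be_{Q_k}.
\]

\begin{claim}\label{clm:rail}
Condition on the rail equations of a cell $c$ of stage $i$.
\begin{enumerate}
\item[(a)] If $c$ is a chain cell, then $Q_k=0$ for all $k$, and $R_{i'}=0$ for all $i'>i$.
\item[(b)] If a set $S$ of rail bits misses some level, then $\E[\rho\chi_S]=0$.
\item[(c)] If $S$ consists of one bit from each factor of a tuple $\tau$, then $\E[\rho\chi_S]=\zeta_c(\tau)$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) The first statement is immediate. For the second, let $v$ be the first node greater than $i$ on the path from the root to $i'$. Subtrees are intervals in preorder. Hence the parent of $v$ is $i$ or an ancestor of $i$, and so $z_v=0$. For the same reason no node in $(v,i']$ has the same depth as $v$, so $z_v$ is a factor of $R_{i'}$.

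(b) Negating all bits of the missed level preserves the equations and $\chi_S$, and negates $\rho$.

(c) Call a variable active if it is a factor of a tuple in the support of $\zeta_c$. A bit of an inactive variable is uniform, and independent of the active variables and of the other levels. So the expectation is $0$ if $\tau$ has an inactive factor. Only one level can contain more than one active variable, so the remaining tuples are exactly those in the support of $\zeta_c$. For these, $\chi_S=\tau=\zeta_c(\tau)\rho$.
\end{proof}

\subsection{Data.}
Stage $i$ owns $2(T_i+1)$ registers. Their values are the binary digits of two integers $U_i,V_i$, which are therefore linear forms. Let $U_i^*,V_i^*$ be the top digits. To \emph{orient} stage $i$ by a sign $\sigma$ is to write $(U_i^*,V_i^*)=(1,0)$ if $\sigma=1$, and $(0,1)$ otherwise.

Each chain cell of stage $i$ has a network with its own private variables. The inputs are a sign $\delta$ and an integer $0\le W<2^{T_i}$. The network writes
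\[
(U_i,V_i)=(W+1,W)\ \text{ if }\delta=1,\qquad (U_i,V_i)=(W,W+1)\ \text{ if }\delta=-1.
\]
The network of cell $(i,\eta)$ also orients stage $i-1$ by $-\eta\delta$. We use a ripple-carry incrementer, handling one digit at a time and writing each register as soon as its value is known. So the network has at most $C_0T_i$ equations, for an absolute constant $C_0$. At any time only $O(1)$ of the variables already used are needed later. Fix $B\ge16C_0$.

The circuit cells share two networks on disjoint variables. The first has a sign $\delta$ as input and orients stage $K$ by $\delta$. The second evaluates $\phi$. Its output shares $y_1,\dots,y_j$ are private and are not written to a register.

Let $E_c$ be the list of affine forms consisting of the rail equations of $c$, then its networks, and then some \emph{dummy equations} $w=0$ on new data variables. The \emph{core} $A_c$ is the set on which $c$ is selected and all of $E_c$ vanishes.

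\begin{claim}\label{clm:mass}
If $M$ is large enough, the numbers of dummy equations can be chosen so that $A_0$ has measure $\mu_0$, each $A_{(i,\eta)}$ has measure $\mu_i/2$, and each $A_\omega$ has measure $2^{\nu-1}\mu_{K+1}$.
\end{claim}
\begin{proof}
Each dummy equation halves the measure. So it suffices to show that, without them, the measure is a power of two that is at least the target.

A cell of stage $i$ is selected with probability $2^{-s}$, where $s$ is the total number of children of its ancestors in the marker tree. Thus $s\le\sum_{v\le i}(2B\lambda_v+2^j+2)$. The cell has at most $\sum_{v\le i}B\lambda_v+i+2j+5$ rail equations. By (\ref{eq:basic}) these two numbers sum to $O(\lambda_i)$, with a constant independent of $M$. Their sum is therefore at most $M\lambda_i/4$.

The network of a chain cell holds with probability at least $4^{-C_0T_i}\ge2^{-M\lambda_i/4}$. The networks of a circuit cell hold with probability $2^{-O(N)}\ge 2^{-M\lambda_K/4}$, since $N\le\lambda_K$. In both cases the measure is a power of two that is at least $2^{-M\lambda_i/2}$, and the target is at most this.
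\end{proof}

All circuit cells need the same number of dummy equations, and we let them share the dummy variables. The data variables then have the same law on all cores $A_\omega$. By (\ref{eq:basic}) the total number of variables is $O(\lambda_{K+1}+\ell)=O(N+d)$.

\subsection{The two functions.}
For $b=\pm1$, let $f_b$ be $\lead$ of the following list:
\begin{enumerate}
\item the selection polynomials;
\item the polynomials $m_c\cdot e$, for each cell $c$ and each $e\in E_c$, in order;
\item the polynomial $(j-1)Q_0\,(U_K^*-V_K^*)+\sum_{k=1}^jQ_k\,\tilde y_k$;
\item the polynomials $b\,R_i\,(U_i-V_i)$, for $i=K,K-1,\dots,0$.
\end{enumerate}
All of them have degree at most $d$. For $v\in\bits^{j+1}$ define
\[
H(v)=\sign\big((j-1)v_0+v_1+\dots+v_j\big)=v_0-2v_0\prod_{k=1}^j\frac{1-v_0v_k}{2}.
\]
Since $j$ is even, the argument of the sign is never zero. The function $H$ is odd, and its top Fourier coefficient is $-2^{1-j}$.

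If no cell is selected, $f_b$ is decided by item 1. If $c$ is selected but $x\notin A_c$, then $f_b=m_c\cdot\lead(E_c)$. On $A_c$, Claim~\ref{clm:rail}(a) gives $f_b=\rho\,g_c$, where
\begin{equation}\label{eq:core}
g_c=b\,\delta\quad\text{for a chain cell},\qquad
g_\omega=H(\omega_0\delta,\omega_1\tilde y_1,\dots,\omega_j\tilde y_j)\quad\text{for a circuit cell}.
\end{equation}
So the list has no common zero, and $f_b$ is a degree-$d$ PTF by Fact~\ref{fact:lead}.

\section{The Chow parameters and their analysis}\label{sec:analysis}

Fix $S$ with $|S|\le d$. We split $\E[f_b\chi_S]$ into the contributions of the different regions. Call a quantity \emph{known} if it does not depend on $b$ and can be computed exactly from $(d,r,\phi)$ in time $(N+d)^{O(d)}$.

\subsection{Outside the cores.}
\begin{lemma}\label{lem:out}
The contribution of the points outside all cores is known.
\end{lemma}
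\begin{proof}
The region where no cell is selected, and the function on it, depend only on the $O(\log N)$ trits of the marker tree. We enumerate their values.

Now let $c$ be a cell. Write $S=S_1\cup S_2$, where $S_1$ is the set of marker bits in $S$. The points where $c$ is selected and $x\notin A_c$ contribute
\[
\E[m_c\,\chi_{S_1}\mathbf 1_{c\text{ selected}}]\cdot\E[\lead(E_c)\,\chi_{S_2}].
\]
The first factor is found by enumeration. It vanishes unless $S_1$ contains a bit from each of the $\ell$ factors of $m_c$. So we may assume that $S_2$ is empty or is a single variable $w$.

Split the second factor according to the first nonzero form $e$ of $E_c$. The term for $e$ is the probability that all earlier forms vanish, a known power of two, times the conditional expectation of $\sign(e)\mathbf 1_{e\ne0}\,\chi_{S_2}$. This is immediate when $e$ is a rail or dummy equation, given the mean of $w$.

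Suppose that $e$ is a half-adder equation. Its two new variables are still uniform. So we need only the joint law of its two inputs and $w$ in a partial run. Different networks of $c$ are independent of each other and of the rail bits.

In the network for $\phi$, these three variables are functions of at most four wires, so Lemma~\ref{lem:isw}(b) applies. Every other network keeps only $O(1)$ variables in use at a time. There the joint law of any three variables is found by dynamic programming along the list. The same two methods give the mean of $w$.
\end{proof}

\subsection{Inside the cores.}
On $A_c$ the marker bits, the rail bits and the data variables are three independent groups. Moreover,
\[
\E[g_c\mid A_c]=0 .
\]
For a chain cell this holds because $\delta$ is uniform. For a circuit cell, expand the odd function $H$. Terms containing $\delta$ have mean zero, since $\delta$ is independent of $y$. Every other term is a product of between $1$ and $j-1$ output shares, and has mean zero by Lemma~\ref{lem:isw}(a).

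So a core contributes only if $S$ contains a data variable and, by Claim~\ref{clm:rail}(b), a rail bit from every level. Since $|S|\le\ell+1$, the set $S$ must then consist of one data variable $w$ and one bit from each factor of a tuple $\tau$. By Claim~\ref{clm:rail}(c), the contribution of $A_c$ is
\begin{equation}\label{eq:in}
\Pr[A_c]\cdot\zeta_c(\tau)\cdot\E[g_c\,\tilde w\mid A_c].
\end{equation}
We regard these contributions as a matrix indexed by $(\tau,w)$, and identify such a matrix with the corresponding vector indexed by sets $S$.

Define a vector $\theta_i$ indexed by data variables. Put $\theta_i(w)=\beta_w/2$ if $w$ lies in the register of $U_i^*$, put $\theta_i(w)=-\beta_w/2$ if $w$ lies in the register of $V_i^*$, and put $\theta_i(w)=0$ otherwise. If stage $i$ is oriented by a uniform sign $\sigma$, then Lemma~\ref{lem:net}(b) gives $\E[\sigma\tilde w]=\theta_i(w)$ for all $w$ in these two registers. Set
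\[
\Delta=\mu_{K+1}\,\be_{R_K}\otimes\theta_K .
\]

\begin{lemma}\label{lem:chain}
The cores of the chain cells together contribute $b\Delta$.
\end{lemma}
\begin{proof}
We claim that on $A_{(i,\eta)}$, for every data variable $w$,
\begin{equation}\label{eq:tel}
\E[\delta\,\tilde w]=2^{-T_i}\theta_i(w)-\eta\,\theta_{i-1}(w).
\end{equation}
If $w$ is private, a dummy, or not used by the cell, both sides are zero; for private variables this is Lemma~\ref{lem:net}(a). If $w$ lies in a top register of stage $i-1$, the claim holds because that stage is oriented by $-\eta\delta$.

If $w$ lies in the register of digit $t$ of $U_i$, then Lemma~\ref{lem:net}(b) gives
\[
\E[\delta\tilde w]=\frac{\beta_w}{2}\,2^{-T_i}\sum_{W=0}^{2^{T_i}-1}\big((W+1)_t-W_t\big)
=\frac{\beta_w}{2}\,2^{-T_i}\,\mathbf 1_{t=T_i}.
\]
For $V_i$ the sign is reversed. This proves (\ref{eq:tel}). The same formula holds on $A_0$, without its second term.

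By (\ref{eq:in}), cell $0$ contributes $b\,\mu_1\be_{R_0}\otimes\theta_0$. Stage $i\ge1$ contributes
\[
b\,\frac{\mu_i}{2}\sum_{\eta=\pm1}(\be_{R_i}+\eta\,\be_{R_{i-1}})\otimes(2^{-T_i}\theta_i-\eta\,\theta_{i-1})
=b\big(\mu_{i+1}\,\be_{R_i}\otimes\theta_i-\mu_i\,\be_{R_{i-1}}\otimes\theta_{i-1}\big).
\]
The sum over $i$ telescopes to $b\Delta$.
\end{proof}

\begin{lemma}\label{lem:circ}
The cores of the circuit cells together contribute $2\,\#\phi\cdot\Delta$ plus a known vector.
\end{lemma}
\begin{proof}
These cores have total measure $2^{j+\nu-1}\mu_{K+1}$ and a common law of the data variables. Put $v=(\delta,\tilde y_1,\dots,\tilde y_j)$. We average $\zeta_\omega(\tau)\,g_\omega$ over $\omega$. A character of $\omega$ has nonzero mean only if it is trivial or is the product of all $j+1$ coordinates. Also, $H$ has no terms of even degree.

For $\tau=Q_k$, only the terms of $H$ indexed by $\{k\}$ and by its complement can survive. The complement has even size $j$, so the average is $\widehat H(\{k\})\,v_k$. We thus need $\E[v_k\tilde w]$. For $k=0$ this is $\theta_K(w)$. For $k\ge1$ it is known by Lemma~\ref{lem:isw}(b) if $w$ belongs to the network for $\phi$, and it is zero otherwise.

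For $\tau=R_K$, only the top term survives, and the average is $-2^{1-j}\,\delta\prod_k\tilde y_k$. The product $\prod_k\tilde y_k$ is $-1$ exactly when $\phi$ accepts its uniform input. Since the two networks are independent,
\[
\E\Big[\delta\prod_k\tilde y_k\cdot\tilde w\Big]=(1-2^{1-\nu}\#\phi)\,\theta_K(w).
\]
In particular this is zero when $w$ belongs to the network for $\phi$, because $\delta$ then averages out. So the row $R_K$ contributes
\[
2^{j+\nu-1}\mu_{K+1}\cdot(-2^{1-j})(1-2^{1-\nu}\#\phi)\,\be_{R_K}\otimes\theta_K=(2\,\#\phi-2^\nu)\Delta .
\]
All other rows vanish, and $\Delta$ is known.
\end{proof}

\section{The Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
By Lemmas~\ref{lem:out}, \ref{lem:chain} and~\ref{lem:circ}, there is a known vector $\vec\kappa$ such that
\[
\chow_{f_b}=\vec\kappa+(b+2\,\#\phi)\,\Delta\qquad\text{for }b=\pm1 .
\]
Put $\vec\alpha=\vec\kappa+\Delta$. We have $b+2\,\#\phi=1$ both for $(\#\phi,b)=(0,1)$ and for $(\#\phi,b)=(1,-1)$. This proves (a).

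Take $A=A_0$, whose measure is $2^{-MBr}$. By (\ref{eq:core}), $f_b=b\rho\delta$ on $A$. This proves (b), with $C=MB$.

To sample from $A$, choose the marker and rail bits uniformly subject to the conditions of cell $0$. Then run its network, set its dummies to $0$, and choose all other variables uniformly. This also yields $f_+=\rho\delta$, and proves (c).
\end{proof}

A reconstruction algorithm can now tell $\#\phi=0$ from $\#\phi=1$. Run it on $\vec\alpha$ with $\eps=2^{-Cr}/10$, obtaining $h$. Draw a uniform $x\in A$, and answer ``$\#\phi=0$'' if $h(x)=f_+(x)$. A successful $h$ errs on at most a tenth of $A$. So the answer is correct with probability at least $\frac34\cdot\frac9{10}>\frac23$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma=1/(2C+4)$, and fix $d$. Given $\phi$ of size $N>F_d(2)$, let $r$ be least with $F_d(r)\ge N$. For $\eps=2^{-Cr}/10$ we have $\lceil\gamma\log(1/\eps)\rceil\le\lceil r/2\rceil\le r-1$, and $F_d(r-1)<N$. So the test above takes time $\poly(N)$, and $\NP=\RP$ by \cite{VV}.

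The statement for $d=2$ holds because $F_2(x)\ge2^x$. For the other two, note that $x\mapsto\max_{y\le2^{x/\gamma}}G(y)$ is elementary, or primitive recursive, when $G$ is. It is therefore eventually dominated by $F_3$, or by some $F_d$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Take $r=2$, $\eps_0=2^{-2C}/10$ and $d=\alpha(N)$. Since $F_k(2)\ge k+2$, for all large $N$ we have
\[
G(d)\le F_{d-2}(d)\le F_{d-2}(F_{d-2}(2))=F_{d-1}(2)<N .
\]
So the test takes time $N^{O(\alpha(N))}$. The polynomial blow-up in the reduction of \cite{VV} changes $\alpha$ by at most a constant.
\end{proof}

\section{Conclusions and Open Problems}

For every $d\ge2$, approximating a PTF from its exact Chow parameters is intractable once $1/\eps$ exceeds a very slowly growing function of $n$. With the least possible $r$, Theorem~\ref{thm:red} gives hardness at $\eps=1/\poly(n)$ for $d=2$, and at $\eps=2^{-O(\log^*n)}$ for $d=3$. In particular, the quasi-polynomial algorithm of \cite{DDFS} has no analogue in degree $2$ unless $\NP$ has randomized quasi-polynomial-time algorithms.

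Our results leave the following untouched.
\begin{itemize}
\item We prove nothing about $d=1$. The construction needs the product of a marker and a linear form.
\item Our bound matches that of \cite{DK} only in the level of the hierarchy, and only up to an additive constant. We do not determine the exact running time for any $d$.
\item Is the problem \#P-hard? Our chain has two positions, so it can absorb only a count that is promised to take one of two values.
\item Can $\eps_0$ in Theorem~\ref{thm:const} be taken arbitrarily close to $1/2$?
\end{itemize}

\begin{thebibliography}{DDFS14}
\bibitem[BG22]{BG} A.~Broadbent and A.~B. Grilo. QMA-hardness of consistency of local density matrices with applications to quantum zero-knowledge. \emph{SIAM J. Comput.} 51, 2022.
\bibitem[BGS14]{BGS} G.~Bresler, D.~Gamarnik and D.~Shah. Hardness of parameter estimation in graphical models. \emph{NIPS}, 2014.
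\bibitem[Bru90]{Bruck} J.~Bruck. Harmonic analysis of polynomial threshold functions. \emph{SIAM J. Discrete Math.} 3, 1990.
\bibitem[Cho61]{Chow} C.~K. Chow. On the characterization of threshold functions. \emph{Symposium on Switching Circuit Theory and Logical Design}, 1961.
\bibitem[DDFS14]{DDFS} A.~De, I.~Diakonikolas, V.~Feldman and R.~A. Servedio. Nearly optimal solutions for the Chow Parameters Problem and low-weight approximation of halfspaces. \emph{J. ACM} 61, 2014.
\bibitem[DK19]{DK} I.~Diakonikolas and D.~M. Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). \emph{STOC}, 2019. arXiv:1811.03491.
\bibitem[DP19]{DP} I.~Diakonikolas and C.~Pavlou. On the complexity of the inverse semivalue problem for weighted voting games. \emph{AAAI}, 2019. arXiv:1812.11712.
\bibitem[GNR15]{GNR} P.~Gopalan, N.~Nisan and T.~Roughgarden. Public projects, Boolean functions, and the borders of Border's theorem. \emph{EC}, 2015.
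\bibitem[ISW03]{ISW} Y.~Ishai, A.~Sahai and D.~Wagner. Private circuits: securing hardware against probing attacks. \emph{CRYPTO}, 2003.
\bibitem[LW70]{LW} M.~H. L\"ob and S.~S. Wainer. Hierarchies of number-theoretic functions I, II. \emph{Arch. Math. Logik Grundlagenforsch.} 13, 1970.
\bibitem[Mon15]{Mon} A.~Montanari. Computational implications of reducing data to sufficient statistics. \emph{Electron. J. Stat.} 9, 2015.
\bibitem[OS11]{OS} R.~O'Donnell and R.~A. Servedio. The Chow Parameters Problem. \emph{SIAM J. Comput.} 40, 2011.
\bibitem[VV86]{VV} L.~G. Valiant and V.~V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.} 47, 1986.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:isw}}\label{app}

The argument is that of \cite{ISW}.

(a) Fix the input sharings of an AND gate. Then $o$ is a fixed vector plus $\sum_{i<k}r_{ik}(\be_i+\be_k)$, modulo $2$. This sum is uniform on the vectors of even weight.

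(b) Assign indices to the wires as follows. An $i$-th share, or a partial sum of $o_i$, has index $i$. The wires $a_ib_k$, $r_{ik}$ and $r_{ik}\oplus a_ib_k$ have indices $i$ and $k$. Let $I$ be the set of indices of the four given wires, so that $|I|\le8<j$. Let $\mathcal W$ be the set of all wires whose indices all lie in $I$.

The input shares in $\mathcal W$ are independent and uniform, whatever the inputs are. Within an AND gate, the wires in $\mathcal W$ are functions of three things:
\begin{itemize}
\item the shares $a_i,b_i$ with $i\in I$;
\item the random values $r_{ik}$ with $i<k$ both in $I$;
\item the values $r_{ik}$ with $i\in I$ and $k\notin I$.
\end{itemize}
Each value of the third kind is the fresh random value of the pair $\{i,k\}$ plus a function of the gate's input sharings. So these values are uniform, and independent of one another, of the values of the second kind, and of all earlier wires. By induction over the gates, the law of $\mathcal W$ does not depend on the inputs.

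There is some $k\notin I$. Hence the outputs $(o_i)_{i\in I}$ of each AND gate are uniform and independent of all earlier wires. To compute the law of the four wires, we may therefore replace every AND gate that contains none of them by $|I|$ fresh uniform values. At most four gates remain. They depend on a constant number of uniform values, which we enumerate. \qed

\end{document}
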